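\documentclass[12pt]{amsart}
\usepackage{amssymb}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{rems}[thm]{Remarks}
\numberwithin{equation}{section}

\newcommand{\G}{\mathbb G}
\newcommand{\C}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\KK}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\FF}{\mathcal F}
\newcommand{\CC}{\mathcal C}
\newcommand{\DD}{\mathcal D}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\II}{\mathcal I}
\newcommand{\RR}{\mathcal R}
\newcommand{\id}{\text{\textup{id}}}
\newcommand{\ul}[1]{\,\underline{#1}\,}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}
\DeclareMathOperator{\ad}{Ad}
\DeclareMathOperator{\dist}{dist}
\newcommand{\clspn}{\operatorname{\overline{span}}}

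\begin{document}
\title[Classification of $\OO_\infty$-stable coactions]{Cuntz-Pimsner algebras and the classification of $\OO_\infty$-stable coactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify all actions of a regular locally compact quantum group on separable $C^*$-algebras, up to cocycle conjugacy after tensoring with $\OO_\infty\otimes\KK$, by a refinement of equivariant $KK$-theory. No nuclearity, exactness, simplicity, amenability or outerness is assumed.
We apply this to extend the dynamical Kirchberg-Phillips theorem to these quantum groups and to a class of nonamenable actions, all of which turn out to be stably cocycle conjugate to coactions on Cuntz-Pimsner algebras.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Pimsner's construction \cite{Pi}, in the general form given to it by Katsura \cite{Kat}, turns a $C^*$-correspondence $X$ into a $C^*$-algebra $\OO_X$, and symmetries of $X$ tend to survive the passage.
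For group actions see \cite{HN}. Kaliszewski, Quigg and Robertson \cite{KQR} showed how a group coaction on $X$ induces one on $\OO_X$, and Kim \cite{Kim} treated Hopf $C^*$-algebras.
Much of the later work concerns crossed products of the induced systems. For group actions the outcome is now known: reduced crossed products commute with Pimsner's construction \cite{DT1,MS}, while full ones need not \cite{MS,DT2}.

Two more basic questions are which dynamical systems arise in this way, and when two of them are the same.
For amenable group actions on nuclear algebras there is a good answer.
By work of Kumjian, Meyer, and Ozawa and Suzuki \cite{Kum,Mey,OS}, each such action is $KK$-equivalent to an action on a Cuntz-Pimsner algebra that is a Kirchberg algebra.
Gabe and Szab\'o \cite{GS}, extending the theorem of Kirchberg and Phillips \cite{Kir,Phi}, proved that amenable, isometrically shift-absorbing actions on stable Kirchberg algebras are classified by equivariant $KK$-theory.
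In the nonsimple case there is Kirchberg's classification of nuclear $\OO_\infty$-stable algebras \cite{Kir,Gab2}, and a dynamical $\OO_2$-stable version \cite{PS}.
Parts of the corresponding machinery have been built for tensor categories \cite{AKK,GKN,QAP}.
All of these classification theorems assume nuclearity, and the dynamical ones assume amenability of the action.

In this paper we show that these hypotheses can be dropped.
Let $\G$ be a regular locally compact quantum group, and let $A$ and $B$ be arbitrary separable $\G$-$C^*$-algebras.
Our main result, Theorem~\ref{main}, says that
\begin{quote}
\emph{$A\otimes\OO_\infty\otimes\KK$ and $B\otimes\OO_\infty\otimes\KK$ are cocycle conjugate if and only if $A$ and $B$ are tightly $KK^\G$-equivalent,}
\end{quote}
and that the $KK^\G$-class of every tight equivalence is induced by a cocycle conjugacy.
A $KK^\G$-equivalence is \emph{tight} when its cycles are weakly contained in a pair of correspondences that are inverse to each other up to weak equivalence, and the homotopies involved are weakly contained in multiples of the identity correspondences.
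For nuclear algebras without an action, weak containment is governed by ideals, so tightness plays the role of the ideal structure in Kirchberg's theorem. To our knowledge the result is new even when $\G$ is trivial.

Weak containment can be hard to decide, but there are large classes in which tightness reduces to ordinary $KK^\G$-theory and one further invariant.
We single out a class of actions on Kirchberg algebras, amenable or not, which is classified by $KK^\G$ together with a \emph{type}, a tensor ideal of representations of $\G$ (Theorem~\ref{KP}).
The amenable case is the dynamical Kirchberg-Phillips theorem for all regular locally compact quantum groups (Corollary~\ref{amenable}). The other types give new results already for free groups.
After stabilization, every action in this class comes from a correspondence coaction by the construction of \cite{KQR} (Theorem~\ref{range}).

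The proof uses neither an embedding theorem nor a stable uniqueness theorem, but it owes much to earlier ideas.
Restricting Kasparov cycles by a condition on their coefficients goes back to Skandalis \cite{Ska} and Kirchberg \cite{Kir}, and our weak containment is a form of the approximate domination in \cite{GS}; see also \cite{Has}.
The algebras in Section~\ref{intertwiners} are sequential relatives of the localization algebras of \cite{DWW}.
That an embedding inducing an equivalence can be perturbed to an isomorphism is the theme of \cite{Sch}, in the simple nuclear case.

After the preliminaries, we show in Section~\ref{intertwiners} that a tight equivalence given by an inclusion of $\OO_\infty$-stable algebras can be perturbed to a stable cocycle conjugacy.
Section~\ref{coactions} contains the facts we need about coactions on Cuntz-Pimsner algebras.
In Section~\ref{classification} we replace an arbitrary tight equivalence by two embeddings into one Cuntz-Pimsner algebra, which proves the main theorem.
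Section~\ref{apps} contains the applications.

\section{Preliminaries}\label{prelim}

Throughout, $\G$ is a regular locally compact quantum group whose Hilbert space $L=L^2(\G)$ is separable.
We write $S\subset B(L)$ for the reduced algebra $C_0(\G)$, and $W$ and $V$ for the left and right multiplicative unitaries, so that
\[
\Delta(s)=W^*(1\otimes s)W=V(s\otimes 1)V^*.
\]
This covers second countable locally compact groups $G$, their duals (for which $S=C^*_r(G)$), and compact and discrete quantum groups with separable $L$.
Our general references are \cite{BS,NV}.

A \emph{system} is a separable $C^*$-algebra $A$ with an injective coaction $\delta:A\to M(A\otimes S)$ such that $\clspn\delta(A)(1\otimes S)=A\otimes S$.
All coactions are called $\delta$, and homomorphisms of systems are equivariant.
Auxiliary tensor factors such as $\KK$, $\OO_n$ and $C[0,1]$ carry the trivial coaction.
A \emph{correspondence} $E:A\to B$ is a countably generated Hilbert $B$-module with a compatible coaction satisfying
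\[
\clspn\delta(E)(1\otimes S)=\clspn(1\otimes S)\delta(E)=E\otimes S,
\]
together with an equivariant, possibly degenerate, action of $A$ by adjointable operators.
By regularity, the displayed condition survives perturbation by a cocycle \cite{Vae,NV}.
We call $E$ \emph{proper} if $A$ acts by compact operators.
For $T\in\LL(E,F)$ we define $\delta(T)$ by $\delta(T)\delta(\xi)=\delta(T\xi)$.

We abbreviate $E\otimes_BF$ to $EF$, and write $A$ for the identity correspondence. Thus $AE$ is the essential part of $E$.
The sum of countably many copies of $E$ is $E^\infty$, and $E[0,1]=C([0,1],E)$.
For a homomorphism $\phi:A\to B$ we write $\ul\phi$ for the module $B$ with left action $\phi$.

A \emph{cocycle conjugacy} from $A$ to $B$ is an isomorphism $\phi$ of $C^*$-algebras together with a unitary $u\in M(B\otimes S)$ such that
\[
(\id\otimes\Delta)(u)=(u\otimes1)(\delta\otimes\id)(u),\qquad
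(\phi\otimes\id)\circ\delta=\ad u\circ\delta\circ\phi .
\]
It makes $B$, with coaction $b\mapsto u\delta(b)$, an equivariant imprimitivity bimodule.
Conversely, if $E:A\to B$ is an equivariant imprimitivity bimodule, then $E\otimes\KK\cong B\otimes\KK$ as Hilbert modules \cite{BGR}, so $E\otimes\KK$ comes from a cocycle conjugacy.
Hence stable cocycle conjugacy is the same thing as equivariant Morita equivalence.

Let $(e_n)$ be an approximate identity for $\KK(E)$. The elements
\[
[e_n,a]\in\KK(E),\qquad (\delta(e_n)-e_n\otimes1)(1\otimes s)\in\KK(E)\otimes S
\qquad(a\in A,\ s\in S)
\]
tend to $0$ strictly, hence weakly. After passing to convex combinations they tend to $0$ in norm, and we then call $(e_n)$ \emph{special}.
Subsequences of a special approximate identity are special.

For a Banach space $F$ put $\QQ(F)=\ell^\infty(F)/c_0(F)$.
Let $E,F:A\to B$, and let $v:AE\to\QQ(F)$, written $v\xi=(v_n\xi)$, be a linear map with
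\begin{equation}\label{v1}
\<v_n\xi,v_n\eta\>\to\<\xi,\eta\>,\qquad v(a\xi)=a\,v(\xi).
\end{equation}
Then $\xi\otimes s\mapsto(v_n\xi\otimes s)$ extends to an isometry $v\otimes\id:AE\otimes S\to\QQ(F\otimes S)$.

\begin{defn}
Such a map $v$ is a \emph{weak embedding} if, for $\xi\in AE$ and $s\in S$,
\begin{equation}\label{v2}
\begin{split}
(v\otimes\id)\bigl(\delta(\xi)(1\otimes s)\bigr)&=\bigl(\delta(v_n\xi)(1\otimes s)\bigr)_n,\\
(v\otimes\id)\bigl((1\otimes s)\delta(\xi)\bigr)&=\bigl((1\otimes s)\delta(v_n\xi)\bigr)_n.
\end{split}
\end{equation}
We write $E\prec F$ if a weak embedding exists, $E\preceq F$ if $E\prec F^\infty$, and $E\approx F$ if $E\preceq F\preceq E$.
A system $A$ is \emph{properly infinite} if $A^\infty\prec A$.
\end{defn}

These relations depend only on essential parts, and when using them we do not distinguish $E$ from $AE$.
We call a correspondence \emph{plain} if the coactions on it and on its coefficient algebras are trivial.

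\begin{lem}\label{calculus}
\begin{enumerate}
\item The relation $\prec$ is transitive, holds for subcorrespondences, and is compatible with countable direct sums.
\item If $E\prec F$, then $E'E\prec E'F$ and $EE'\prec FE'$ whenever these make sense.
\item If $E\prec F$ are plain, then $E'\otimes E\prec E'\otimes F$ for the external tensor product with any correspondence $E'$.
\item Given $A$ and $B$, there is a nondegenerate $X:A\to B$ with $E\prec X$ for all $E:A\to B$.
\end{enumerate}
\end{lem}

\begin{proof}
To a sequence $(\xi_i)$ in $AE$ attach its \emph{coefficients}
\[
\<\xi_i,a\xi_j\>\in B,\qquad \<\xi_i\otimes s,\delta(\xi_j)\>,\ \<\delta(\xi_i),(1\otimes s)\delta(\xi_j)\>\in B\otimes S,
\]
where $a$ and $s$ run through countable dense subsets of the unitization of $A$ and of $S$.
They form a point in a fixed separable metrizable space.
If $v$ is a weak embedding, the coefficients of $(v_n\xi_i)_i$ converge to those of $(\xi_i)$, and we may take $v_n\xi_i\in AF$.
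Conversely, suppose that $(\xi_i)$ is dense in $AE$ and that its coefficients are the limit of those of sequences $(\eta^n_i)_i$ in $AF$.
The norms of
\[
a\xi_i-\xi_j,\qquad\delta(\xi_i)(1\otimes s)-\textstyle\sum_j\xi_j\otimes s_j,\qquad(1\otimes s)\delta(\xi_i)-\sum_j\xi_j\otimes s_j
\]
are continuous functions of the coefficients. So $v\xi_i=(\eta_i^n)_n$ extends to a weak embedding.
Thus $E\prec F$ exactly when the coefficients of $E$ lie in the closure of those of $F$.
This gives transitivity, and the rest of (1) is clear.
For (4), choose a countable dense subset of the set of all coefficients of all $E$, and add up nondegenerate correspondences realizing it.

For (2) and (3), the maps $\eta\otimes\xi\mapsto(\eta\otimes v_n\xi)$ and $\xi\otimes\eta\mapsto(v_n\xi\otimes\eta)$ satisfy \eqref{v1} on finite sums, and so extend to the completions.
The coaction on a tensor product is the product of the coactions. Hence \eqref{v2} follows by moving $1\otimes s$ through the two factors in turn, approximating each time by a finite sum of elementary tensors.
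\end{proof}

\begin{rem}\label{nuclear}
For plain correspondences only the completely positive maps $a\mapsto[\<\xi_i,a\xi_j\>]$ matter. We use two standard consequences.
\begin{enumerate}
\item If $N$ is unital, separable and nuclear, then $N\prec H\otimes N$ for some unital representation of $N$ on a separable Hilbert space $H$.
This is the completely positive approximation property combined with Stinespring's theorem.
\item If $N$ is simple, separable and nuclear, any two nonzero nondegenerate plain correspondences $N\to N$ satisfy $E\approx F$.
Indeed, by \cite[Theorem~3.3]{Gab1}, a nuclear map $\phi$ on an exact algebra approximately dominates another nuclear map $\psi$ as soon as $\psi(J)$ lies in the ideal generated by $\phi(J)$ for each ideal $J$.
\end{enumerate}
\end{rem}

A \emph{Kasparov module} $x=(E_+,E_-,F)$ from $A$ to $B$ consists of correspondences $E_\pm$ and an operator $F\in\LL(E_+,E_-)$ such that
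\[
[F,a],\quad(F^*F-1)a,\quad(FF^*-1)a,\quad(\delta(F)-F\otimes1)y,\quad y(\delta(F)-F\otimes1)
\]
are compact for all $a\in A$ and $y\in A\otimes S$.
A \emph{homotopy} is a Kasparov module from $A$ to $B[0,1]$, and the homotopy classes form the group $KK^\G(A,B)$ of \cite{BS}.
A proper correspondence $P$ gives a module $[P]=(P,0,0)$.
We write $x\preceq Y$ if $E_+\oplus E_-\preceq Y$.

\begin{defn}\label{tight}
Nondegenerate correspondences $Y:A\to B$ and $Z:B\to A$ are \emph{weak inverses} if $YZ\approx A$ and $ZY\approx B$.
A \emph{tight equivalence} $(Y,Z,x,x')$ from $A$ to $B$ consists of weak inverses $Y,Z$ and Kasparov modules $x\preceq Y$ and $x'\preceq Z$ such that the Kasparov product $x\otimes x'$ is joined to $[A]$ by finitely many homotopies $\preceq A[0,1]$, and $x'\otimes x$ is joined to $[B]$ by finitely many homotopies $\preceq B[0,1]$.
\end{defn}

An equivariant imprimitivity bimodule is clearly a tight equivalence.
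To compute with this notion, fix a system $A$. A \emph{pointed system} is a pair $(B,Y)$, where $Y:A\to B$ is any correspondence.
A correspondence or Kasparov module $E$ from $(B,Y)$ to $(B',Y')$ is \emph{admissible} if $YE\preceq Y'$, and a homotopy $E$ is admissible if $YE\preceq Y'[0,1]$.

\begin{lem}\label{category}
Admissible Kasparov modules, modulo the equivalence relation generated by admissible homotopies, form a category under the Kasparov product. Its morphism sets are abelian groups and its composition is bilinear. Products with homomorphisms are given by the usual formulas.

If $Y$ and $Y'$ have weak inverses $Z$ and $Z'$, the isomorphisms $(B,Y)\to(B',Y')$ are the classes $x$ that occur in tight equivalences $(ZY',Z'Y,x,x')$. In particular, tight equivalences can be composed.
\end{lem}

\begin{proof}
Admissibility concerns only the underlying correspondence. By Lemma~\ref{calculus} it passes to sums, subcorrespondences and products, and from $E$ to $E[0,1]$.
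So it suffices to recall on which correspondences the constructions of \cite{BS} take place.
A Kasparov product of modules on $E$ and $F$ lives on $EF$.
Its uniqueness, associativity and bilinearity, and the formula for negatives, are given by operator homotopies, which live on constant correspondences.
Its homotopy invariance is obtained by taking the product of a homotopy with a constant homotopy.
A degenerate module on $E$ is contracted on $C_0((0,1],E)$.
Finally, a module on $E$ is joined to a module on its essential part $E'$ by a homotopy on $\{f\in E[0,1]:f(1)\in E'\}$; this is what identifies the product with a homomorphism on the left as a pullback.
All of these are admissible.

For the second part, multiplying on the left by $Z$ and by $Y$ shows that $YE\preceq Y'$ if and only if $E\preceq ZY'$, and likewise for homotopies.
\end{proof}

\section{Approximate intertwiners}\label{intertwiners}

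Let $E,F:A\to B$. We consider bounded sequences $T_n\in\LL(E,F)$ whose \emph{defects}
\[
T_na-aT_n,\qquad(\delta(T_n)-T_n\otimes1)y,\qquad y(\delta(T_n)-T_n\otimes1)
\]
tend to $0$ in norm for all $a\in A$ and $y\in A\otimes S$.
They are closed under adjoints and products, because $T_n\otimes1$ asymptotically commutes with $A\otimes S$.
A bounded sequence is \emph{null} if $T_na\to0$ and $aT_n\to0$ for all $a\in A$. Its defects then tend to $0$ automatically, since $A\otimes S$ is spanned by $\delta(A)(1\otimes S)$.
Dividing by the null sequences, we obtain a $C^*$-category $\DD(E,F)$.
Let $\CC(E,F)$ be the ideal of classes represented by sequences of compact operators, and put $\CC(E)=\CC(E,E)$.

If $(a_n)$ is an approximate identity of $A$, then $(a_nT_na_n)$ and $(T_n)$ have the same class.
Hence $\CC(E,F)=\CC(AE,AF)$, and an element of $\DD$ belongs to $\CC$ whenever all $T_na$ are compact.
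In particular $1_E\in\CC(E)$ if $E$ is proper.
A special approximate identity of $\KK(E)$ defines an element of $\CC(E)$.
An isometry $(T_n)\in\DD(E,F)$ gives a weak embedding $\xi\mapsto(T_n\xi)$.

For any $E':B\to B'$ the map $T\mapsto T\otimes1$ is a functor $\DD(E,F)\to\DD(EE',FE')$.
For a nondegenerate homomorphism $\phi:B\to B'$ this gives a functor $\phi_*$ on $\CC$. Restricting the left action along a nondegenerate homomorphism $\phi:A'\to A$ gives a functor $\phi^*$.

\begin{rem}\label{full}
The homomorphisms $\phi_*$ and $\phi^*$ on $\CC(E)$ take full elements to full elements.
Indeed, let $\Phi$ be one of them, and let $T$ be an element of its codomain. A sufficiently fast subsequence $e$ of a special approximate identity of $\KK(E)$ satisfies $\Phi(e)T=T$.
\end{rem}

\begin{lem}\label{transfer}
Let $v$ be a weak embedding of a nondegenerate $E'$ in $F$, and let $z=(z_n)\in\CC(E,E')$, with each $z_n$ compact.
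Then there is $x=(x_n)\in\CC(E,F)$ with $x^*x=z^*z$.
If $e_n'\in\LL(E')$ and $e_n\in\LL(F)$ satisfy $v\circ e_n'=e_n\circ v$ and $\|e'_nz_n-z_n\|\to0$, we can arrange that $\|e_nx_n-x_n\|\to0$.
\end{lem}

\begin{proof}
By \eqref{v1}, the formula $\theta_{\xi,\eta}\mapsto(\theta_{v_m\xi,\eta})_m$ defines a map $\bar v:\KK(E,E')\to\QQ(\KK(E,F))$ with
\[
\bar v(k)^*\bar v(k')=k^*k',\qquad \bar v(aka')=a\,\bar v(k)\,a'.
\]
So $\bar v$ and $\bar v\otimes\id$ are isometric.
Let $(k_m)$ represent $\bar v(k)$. From \eqref{v2} and $\delta(\theta_{\xi,\eta})=\delta(\xi)\delta(\eta)^*$ we get
\[
(\delta(k_m)y)_m=(\bar v\otimes\id)(\delta(k)y),\qquad (y\delta(k_m))_m=(\bar v\otimes\id)(y\delta(k)).
\]
Thus the upper limit of the norm of each defect of $k_m$ is the norm of the corresponding defect of $k$. Likewise $\limsup_m\|e_nk_m-k_m\|=\|e_n'k-k\|$.
As $A$ and $S$ are separable, we may take for $x_n$ a sufficiently late term of a sequence representing $\bar v(z_n)$.
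\end{proof}

It follows that for $E\preceq Y$ the corner $\CC(Y^\infty)$ of $\CC(Y^\infty\oplus E)$ is full, so the inclusion induces an isomorphism on $K_0$.
We write $\mathsf K(Y)=K_0(\CC(Y^\infty))$. This is the $K_0$-group of the category $\CC$ on the objects $E\preceq Y$; it receives a canonical map from each $K_0(\CC(E))$, and it depends only on the $\approx$-class of $Y$.

The next lemma takes the place of the embedding theorem.

\begin{lem}\label{large}
Suppose that $Y:A\to B$ has a weak inverse and that $B$ is properly infinite.
Then there is a positive contraction $e\in\CC(Y)$ such that for every $E\preceq Y$ and every positive $f\in\CC(E)$ there is $x\in\CC(E,Y)$ with $x^*x=f$ and $ex=x$.
\end{lem}

\begin{proof}
Choose a weak inverse $Z$ with $Z\cong Z^\infty$, so that $A\prec YZ$.
Lemma~\ref{transfer}, applied to $1\in\CC(A)$, gives an isometry $w=(w_n)\in\CC(A,YZ)$ with $w_n$ compact.
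Choose a special approximate identity $e=(e_n)$ of $\KK(Y)$ with $\|(e_n\otimes1)w_n-w_n\|\to0$.

Let $E$ and $f$ be given; we may assume that $E$ is nondegenerate.
Then $w\otimes1\in\DD(E,YZE)$ is an isometry. So $z=(w\otimes1)f^{1/2}\in\CC(E,YZE)$ satisfies $z^*z=f$ and $\|(e_n\otimes1)z_n-z_n\|\to0$.
Now $ZE\prec(ZY)^\infty\prec B^\infty\prec B$.
If $v$ is a weak embedding of $ZE$ in $B$, then $1\otimes v$ is a weak embedding of $YZE$ in $Y$ that intertwines $e_n\otimes1$ with $e_n$.
Apply Lemma~\ref{transfer}.
\end{proof}

\begin{cor}\label{projection}
In this situation $\CC(Y^\infty)$ contains a full, properly infinite projection.
If $Y$ is proper, then $1_Y$ is properly infinite, and is full in $\CC(Y\oplus E)$ for every $E\preceq Y$.
\end{cor}

\begin{proof}
The second statement follows by taking $f=1_Y\oplus1_Y$, and then $f$ arbitrary.
For the first we may assume $Y\cong Y^\infty$, and we construct a scaling element in the sense of \cite{BC}.
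Choose a positive contraction $f\in\CC(Y)$ with $fe=e$.
Lemma~\ref{large} gives $x\in\CC(Y\oplus Y)$ with $x^*x=f\oplus f$ and $(e\oplus0)x=x$.
Then $(1-x^*x)x=0$, so $u=x+(1-x^*x)^{1/2}$ is an isometry in the unitization, and $p=1-uu^*$ is a projection in $\CC(Y\oplus Y)\cong\CC(Y)$.
Since $(0\oplus e)u=0$, we have $p(0\oplus e)=0\oplus e$.
By Lemma~\ref{large} again, every positive element of every $\CC(E)$ with $E\preceq Y$ has the form $z^*z$ with $pz=z$.
So $p$ is full, and taking this element to be $p\oplus p$ shows that $p$ is properly infinite.
\end{proof}

We recall a theorem of Cuntz \cite{Cun} (see \cite[Proposition~4.1.4]{Ror}): if a $C^*$-algebra contains a full, properly infinite projection, then each element of its $K_0$-group is the class of such a projection, and two such projections with the same class are Murray-von Neumann equivalent.

\begin{prop}\label{index}
To each Kasparov module $x\preceq Y$ one can attach $\kappa(x)\in\mathsf K(Y)$, compatibly with $\phi_*$ and $\phi^*$, so that $\kappa([P])=[1_P]$ for proper $P$.
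Under the hypotheses of Lemma~\ref{large}, $\kappa$ is invariant under homotopies $\preceq Y[0,1]$.
\end{prop}

\begin{proof}
Let $x=(E_+,E_-,F)$, let $(e_n)$ be a special approximate identity of $\KK(E_+)$, and put $F_n=F(1-e_n)$.
The defects of $F$ are compact, while $1-e_n$ and $1-\delta(e_n)$ tend strictly to $0$. Since the defects of $e_n$ tend to $0$, so do those of $F_n$.
The operators $(F_n^*F_n-1)a$ and $(F_nF_n^*-1)a$ are compact, so $(F_n)\in\DD(E_+,E_-)$ is unitary modulo $\CC$.
Let $\kappa(x)$ be the image in $\mathsf K(Y)$ of its index, which lies in $K_0(\CC(E_+\oplus E_-))$.
Another choice of $(e_n)$ changes $(F_n)$ by an element of $\CC$. So $\kappa(x)$ is well defined, and it has the stated formal properties.

Let $h\preceq Y[0,1]$ be a homotopy.
By Corollary~\ref{projection} and Remark~\ref{full}, $\CC(Y^\infty[0,1])$ contains a full, properly infinite projection.
Hence $\kappa(h)=[p]$ for a projection $p=(p_n)$ with $p_n\in C([0,1],\KK(Y^\infty))$, and we must show that $[p(0)]=[p(1)]$.
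Choose $k_n$ so that $\|p_n(t)-p_n(t')\|<1/n$ whenever $|t-t'|\le1/k_n$, and put
\[
r_n=\bigoplus_{i=0}^{k_n-1}p_n(i/k_n),\qquad r_n'=\bigoplus_{i=1}^{k_n}p_n(i/k_n).
\]
The defects of $p_n(t)$ are small uniformly in $t$. So these sequences define one and the same projection $r$ in $\CC((Y^\infty)^\infty)$.
The operators $p_n(0)\oplus r_n'$ and $r_n\oplus p_n(1)$ are conjugate by a permutation of the summands, which is an exact intertwiner.
Thus $[p(0)]+[r]=[r]+[p(1)]$.
\end{proof}

The following is a one-sided Elliott intertwining; compare \cite[\S2.3]{Ror} and \cite{Sza}. We use commutators to keep track of the $KK^\G$-class.

\begin{lem}\label{Elliott}
Let $\iota:A\to B$ be a nondegenerate inclusion of systems. Suppose that there is a unitary $w\in\DD(\ul\iota,\ul\iota)$, represented by contractions $w_n\in M(B)$, such that $\dist(w_nbw_n^*,A)\to0$ for all $b\in B$.
Then there is a cocycle conjugacy $A\otimes\KK\to B\otimes\KK$ with the same $KK^\G$-class as $\iota\otimes\id$.
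\end{lem}

\begin{proof}
Here a bounded sequence is null exactly when it tends to $0$ strictly.
Let $p_n\in\KK$ be the projection onto the first $n$ basis vectors, and let $r_n$ be a partial isometry from $p_n$ onto a projection $p_n'$ orthogonal to it. The operators
\begin{multline*}
U_n=w_n\otimes p_n+(1-w_nw_n^*)^{1/2}\otimes r_n^*-(1-w_n^*w_n)^{1/2}\otimes r_n\\+w_n^*\otimes p_n'+1\otimes(1-p_n-p_n')
\end{multline*}
are unitary, and $U_n-w_n\otimes1\to0$ strictly.
So after stabilizing we may assume that the $w_n$ are unitary.

Let $(b_j)$ be dense in $B$, and choose $a_{n,j}\in A$ with $\|w_nb_jw_n^*-a_{n,j}\|\to0$ for each $j$.
Choose $m=m(n)\ge n$ so that $w_m$ commutes up to $1/n$ with $a_{n,j}$ for $j\le n$.
Put $c_n=w_mw_n^*w_m^*w_n$. Then $\|c_nb_jc_n^*-w_mb_jw_m^*\|\to0$, so $\dist(c_nbc_n^*,A)\to0$ for all $b$.
Let $R_t$ be the rotation of $\C^2$ through the angle $(1-t)\pi/2$, let $d_{n,t}=R_t(w_m\oplus1)R_t^*$, and put
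\[
c_{n,t}=d_{n,t}(w_n^*\oplus1)d_{n,t}^*(w_n\oplus1).
\]
This is a path of unitaries from $1$ to $c_n\oplus1$.
Since $\DD$ is closed under products, we have, uniformly in $t$,
\begin{equation}\label{small}
[c_{n,t},a\oplus a]\to0\ \ (a\in A),\qquad (c_{n,t}^*\otimes1)\delta(c_{n,t})\to1\ \text{ strictly}.
\end{equation}

We choose $n_1<n_2<\cdots$ inductively, and put $g_0=1$, $g_k=g_{k-1}c_{n_k}^*$ and
\[
\Gamma_{k-1+t}=(g_{k-1}\oplus1)c_{n_k,t}^*\quad(0\le t\le1),\qquad u_\tau=(\Gamma_\tau\otimes1)\delta(\Gamma_\tau)^*.
\]
Let $(a_j)$ and $(y_j)$ be dense in $A$ and in $M_2(B)\otimes S$. By \eqref{small} we can arrange at step $k$ that
\begin{enumerate}
\item for $j\le k$, the element $g_k^*b_jg_k$ is within $1/k$ of some $a'_{k,j}\in A$;
\item $\|[c_{n_k,t},a\oplus a]\|<2^{-k}$ for all $t$ and all $a\in\{a_j,a'_{l,j}:j\le l<k\}$;
\item $\|(u_\tau-u_{k-1})y_j\|+\|y_j(u_\tau-u_{k-1})\|<2^{-k}$ for $j\le k$ and $k-1\le\tau\le k$.
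\end{enumerate}
By (2), $\Gamma_\tau(a\oplus a)\Gamma_\tau^*$ converges as $\tau\to\infty$, to $\phi(a)\oplus a$, where $\phi:A\to B$ is an injective $*$-homomorphism.
By (1) and (2), $\|b_j-\phi(a'_{k,j})\|\le1/k+2^{-k}$, so $\phi$ is onto.
By (3), $u_\tau$ converges strictly to a unitary $u\oplus1$.
The cocycle identity and the equivariance relation hold for $(\ad\Gamma_\tau,u_\tau)$, and pass to the limit. So $(\phi,u)$ is a cocycle conjugacy.
The family indexed by $\tau\in[0,\infty]$ is a homotopy, which shows that $[\iota]+[\iota]=[\phi,u]+[\iota]$.
\end{proof}

\begin{thm}\label{Whitehead}
Let $A$ and $B$ be properly infinite systems, and let $(P,Z,[P],x')$ be a tight equivalence with $P:A\to B$ proper.
Then $[P]\in KK^\G(A,B)$ is the class of an equivariant imprimitivity bimodule.
\end{thm}

\begin{proof}
Since $B\preceq ZP$ and $A\preceq PZ$, the module $P$ is full and its left action is faithful.
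Replacing $B$ by the Morita equivalent system $\KK(P)$, we may assume that $P=\ul\iota$ for a nondegenerate inclusion $\iota:A\to B$.
We may also assume $Z\cong Z^\infty$.

By Corollary~\ref{projection} and Cuntz's theorem there is a full, properly infinite projection $p=(p_n)\in\CC(Z)$ with $[p]=\kappa(x')$.
By Remark~\ref{full}, the projections $\iota^*p\in\CC(\ul\iota Z)$ and $\iota_*p\in\CC(Z\ul\iota)$ are full, and they are properly infinite. By Proposition~\ref{index},
\[
[\iota^*p]=\kappa([\iota]\otimes x')=[1_A]\in\mathsf K(A),\qquad
[\iota_*p]=\kappa(x'\otimes[\iota])=[1_B]\in\mathsf K(B).
\]
The projections $1_A$ and $1_B$ are also full and properly infinite, by Corollary~\ref{projection}.
Cuntz's theorem, applied in $\CC(A\oplus\ul\iota Z)$ and $\CC(B\oplus Z\ul\iota)$, gives isometries
\[
f\in\CC(A,\ul\iota Z),\quad g\in\CC(B,Z\ul\iota),\qquad ff^*=\iota^*p,\quad gg^*=\iota_*p.
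\]
Then $\iota_*f$ and $\iota^*g$ are isometries with the same range projection $\iota^*\iota_*p$. So $w=(\iota_*f)^*(\iota^*g)$ is a unitary in $\CC(\ul\iota)$.
Represent $f$ and $g$ by compact contractions, and put $w_n=(f_n\otimes1)^*g_n$.
For $b\in B$ we have $\|g_nbg_n^*-bp_n\otimes1\|\to0$, and therefore
\[
\|w_nbw_n^*-\iota(f_n^*bp_nf_n)\|\to0,\qquad\text{where } f_n^*bp_nf_n\in\KK(A)=A.
\]
Now Lemma~\ref{Elliott} applies.
\end{proof}

\section{Coactions on Cuntz-Pimsner algebras}\label{coactions}

Let $C$ be a system, and let $X:C\to C$ be nondegenerate with $X\cong X^\infty$.
Then Katsura's ideal is zero. So $\OO_X$ is the Toeplitz algebra, and it acts faithfully on the Fock module $\FF=\bigoplus_{k\ge0}X^k$.
Write $\iota:C\to\OO_X$ and $t:X^k\to\OO_X$ for the canonical maps.
As in \cite[Proposition~3.1]{KQR} and \cite{Kim}, there is a coaction on $\OO_X$ making $\iota$ and $t$ equivariant. It is the restriction of $\delta$ on $\LL(\FF)$, so it is injective, and $\FF:\OO_X\to C$ is a correspondence.

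We identify $\FF\ul\iota$ with $\bigoplus_kR_k$, where $R_k$ is the right ideal $\clspn t(X^k)\OO_X$.
For $\xi\in X$, the element $t(\xi)$ acts by left multiplication $R_k\to R_{k+1}$. Its adjoint acts by left multiplication $R_{k+1}\to R_k$ and annihilates the summand $R_0$.

\begin{prop}\label{Fock}
We have $\OO_X\preceq\FF\ul\iota$ and $\FF X\ul\iota\prec\OO_X$.
\end{prop}

\begin{proof}
For the first statement we use a truncated form of Popescu's Poisson kernel \cite{Pop}.
Choose a special approximate identity $e_n=\bigoplus_ke_{n,k}$ of $\KK(\FF)$ with $e_{n,k}\in\KK(X^k)$.
The maps $\KK(X^k,X^l)\to\OO_X$, $\theta_{\xi,\eta}\mapsto t(\xi)t(\eta)^*$, are equivariant contractions.
For $k\ge1$ let $g_k$ be the image of $e_{n,k}$, and put $g_0=1$; we suppress the index $n$.
As $n\to\infty$, each $g_k$ asymptotically commutes with $C$, and
\[
(\delta(g_k)-g_k\otimes1)(1\otimes s)\to0,\qquad g_{k+1}t(\xi)-t(\xi)g_k\to0\qquad(s\in S,\ \xi\in X).
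\]
Put $h_k=g_k\cdots g_1g_0$ and $d_k=(1-g_{k+1}^2)^{1/2}h_k$.
Both map $\OO_X$ into $R_k$, and $d_k^*d_k=h_k^*h_k-h_{k+1}^*h_{k+1}$.
They are asymptotically invariant and asymptotically commute with $C$. In the limit they satisfy $d_0t(\xi)=0$ and
\[
z_{k+1}t(\xi)=t(\xi)z_k,\qquad t(\xi)^*z_{k+1}=z_kt(\xi)^*\qquad(z=h\text{ or }d).
\]

Fix $N\ge1$, and let $\gamma_k\geq 0$ be such that $\gamma_k^2$ is the proportion of the integers in $[N,2N)$ that exceed $k$.
Define $T_{n,N}:\OO_X\to\FF\ul\iota\oplus\FF\ul\iota$ by
\[
T_{n,N}b=\Bigl((\gamma_kd_kb)_{0\le k<2N},\ (N^{-1/2}h_kb)_{N\le k<2N}\Bigr),
\]
where the $k$-th entries are placed in $R_k$.
Averaging the identity $\sum_{k<K}d_k^*d_k+h_K^*h_K=1$ over $K\in[N,2N)$ shows that $T_{n,N}$ is an isometry.
Consider its commutator with $t(\xi)$ or $t(\xi)^*$, in the limit $n\to\infty$.
Its first component has norm at most $N^{-1/2}\|\xi\|$, because $|\gamma_{k+1}-\gamma_k|\le N^{-1/2}$ and $\sum_kd_k^*d_k\le1$.
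Its second component consists of two boundary terms, each of norm at most $N^{-1/2}\|\xi\|$.
If we let $N=N(n)\to\infty$ slowly enough, we obtain an isometry in $\DD(\OO_X,\FF\ul\iota\oplus\FF\ul\iota)$. This proves the first statement.

For the second, the shifts on $X\cong X^\infty$ give equivariant isometric bimodule maps $\lambda_n:X\to X$ with $\<\eta,\lambda_n\xi\>\to0$ for all $\xi,\eta$.
On the summand $X^kX\ul\iota$ of $\FF X\ul\iota$ put
\[
v_n(\zeta\otimes\xi\otimes b)=t(\zeta)t(\lambda_n\xi)b.
\]
On each summand $v_n$ is equivariant and preserves inner products.
For elementary tensors in different summands, the inner product of the images contains a factor $\<\eta,\lambda_n\xi\>$ or its adjoint, and so tends to $0$.
The maps $v_n$ intertwine the actions of $C$ and $t(X)$. They intertwine $t(X)^*$ except on the summand $k=0$, where the error again contains such a factor.
Hence $(v_n)$ extends to a weak embedding.
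\end{proof}

\begin{prop}\label{Pimsner}
If $(C,Y)$ is a pointed system and $YX\preceq Y$, then $\iota:(C,Y)\to(\OO_X,Y\ul\iota)$ is an isomorphism in the category of Lemma~\ref{category}.
In particular, taking $Y=0$, the map $\iota$ is always a $KK^\G$-equivalence.
\end{prop}

\begin{proof}
We check that the proof of \cite[Theorem~4.4]{Pi} applies.
Let $\pi_0$ be the Fock representation, and let $\pi_1$ be the representation on $\bigoplus_{k\ge1}X^k=\FF X$, extended by $0$ on $X^0$.
Their difference is compact, so they define a Kasparov module $z$ from $\OO_X$ to $C$ with operator $1$.
On $C$ they differ only on $X^0$, so $[\iota]\otimes z=1$.

For $i=0,1$ let $\tau_i(\xi):R_0\to R_i$ be left multiplication by $t(\xi)$. The formula
\[
t(\xi)\longmapsto\cos\theta\,\tau_0(\xi)+\sin\theta\,\tau_1(\xi)+\pi_1(t(\xi))\otimes1\qquad(0\le\theta\le\pi/2),
\]
with the usual action of $C$, defines a path of representations on $\FF\ul\iota$ from $\id\oplus(\pi_1\otimes1)$ to $\pi_0\otimes1$. All of them agree with $\pi_1\otimes1$ modulo compact operators, and they are equivariant because each of the three terms is.
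This gives a homotopy from $1$ to $z\otimes[\iota]$.

Admissibility of a module with source $(\OO_X,Y\ul\iota)$ depends only on its restriction to $C$. There the homotopy is constant, and $YX^k\preceq Y$ for all $k$. So $z$ and the homotopy are admissible.
\end{proof}

\begin{cor}\label{complete}
Let $Y:A\to C$ and $Z:C\to A$ be nondegenerate, with $YZ\approx A$ and $C\preceq ZY$, and put $X=(ZY)^\infty$.
Then $\OO_X$ is properly infinite, $Y\ul\iota$ and $\FF Z$ are weak inverses, and $\iota:(C,Y)\to(\OO_X,Y\ul\iota)$ is an isomorphism.
\end{cor}

\begin{proof}
We have $YX\preceq Y$. So Proposition~\ref{Pimsner} applies, and $Y\ul\iota\FF Z\approx YZ\approx A$.
By Proposition~\ref{Fock},
\[
\OO_X^\infty\prec(\FF\ul\iota)^\infty\prec(\FF ZY\ul\iota)^\infty=\FF X\ul\iota\prec\OO_X.\qedhere
\]
\end{proof}

\begin{rem}\label{Oinfty}
If $C=Y=Z=A$, then $\OO_X=A\otimes\OO_\infty$. So this system is properly infinite, and $A\to A\otimes\OO_\infty$ is a tight equivalence.
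\end{rem}

\section{Classification}\label{classification}

\begin{prop}\label{cospan}
Let $(Y,Z,x,x')$ be a tight equivalence from $A$ to $B$.
Then there are a properly infinite system $\OO_X$ as in Section~\ref{coactions}, and proper correspondences $P_A:A\to\OO_X$ and $P_B:B\to\OO_X$, such that $[P_A]=x\otimes[P_B]$ and each $P\in\{P_A,P_B\}$ belongs to a tight equivalence of the form $(P,\,\cdot\,,[P],\,\cdot\,)$.
\end{prop}

\begin{proof}
We first turn $x$ into a proper correspondence with values in a split extension of $A\otimes\OO_2$ by $B$, and then apply Corollary~\ref{complete}. All classes are computed in the category of systems pointed over $A$. There $x:(A,A)\to(B,Y)$ is an isomorphism.

Put $A_2=A\otimes\OO_2$, let $\epsilon:A\to A_2$ be the map $a\mapsto a\otimes1$, and point $A_2$ by $\ul\epsilon$.
The unitary group of $\OO_2$ is connected \cite{Cun}, so the identity of $\OO_2$ is homotopic, through unital endomorphisms, to $d\mapsto s_1ds_1^*+s_2ds_2^*$.
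The resulting homotopy on $A_2$ fixes $\epsilon(A)$, so it is admissible. It shows that $[\id]=2[\id]$. Thus $(A_2,\ul\epsilon)$ is a zero object.
Let $H$ be a representation of $\OO_2$ as in Remark~\ref{nuclear}(1), and put $H_A=A\otimes H:A_2\to A$. By Lemma~\ref{calculus}(3),
\begin{equation}\label{A2}
\ul\epsilon H_A=A^\infty,\qquad A_2\prec H_A\ul\epsilon.
\end{equation}

Next we normalize $x=(E_+,E_-,F)$.
After a locally compact perturbation $F$ is a contraction. Adding copies of $E_\mp$ with zero left action, and passing to the usual $2\times2$ unitary dilation, we make $F$ unitary.
Adding the degenerate module $(Y,Y,1)$ makes $E_-$ full. Adding $(E_-^\infty,E_-^\infty,1)$ then gives $E_-\cong E_-\otimes H$, so that the left action on $E_-$ extends equivariantly to $A_2$.
All of these steps are admissible.
We replace $B$ by the Morita equivalent system $\KK(E_-)$, and identify $E_+$ with $E_-$ by means of $F$.
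Now $x=(B_+,B_-,1)$, where both $B_\pm$ are the Hilbert module $B$, and $B_\pm\preceq Y$.
On $B_-$ we have the coaction $\delta$ and the left action $\pi\circ\epsilon$, for an equivariant $\pi:A_2\to M(B)$.
On $B_+$ we have a left action $\phi$ and the coaction $u\delta(\cdot)$, for a cocycle $u$.
The Kasparov conditions say that $\phi(a)-\pi(\epsilon(a))\in B$, and that $u-1$ multiplies $(\pi\otimes\id)(A_2\otimes S)$ into $B\otimes S$ on both sides.

Form the system
\[
C=\{(d,m)\in A_2\oplus M(B):m-\pi(d)\in B\},
\]
with inclusion $j:B\to C$, quotient map $q:C\to A_2$ and splitting $\sigma(d)=(d,\pi(d))$.
Let $R:C\to B$ be the module $B$, on which $(d,m)$ acts by $m$.
The pair $(1,u)$ is a unitary multiplier of $C\otimes S$ and a cocycle.
So the module $C$, with coaction $(1,u)\delta(\cdot)$ and left action $a\mapsto(\epsilon(a),\phi(a))$, is a proper correspondence $C_+:A\to C$.
Up to essential parts,
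\begin{equation}\label{table}
\begin{gathered}
\ul jR=B,\qquad \ul j\ul q=0,\qquad\ul\sigma\ul q=A_2,\\
\ul\epsilon\ul\sigma R=B_-,\qquad C_+R=B_+,\qquad C_+\ul q=\ul\epsilon.
\end{gathered}
\end{equation}
Let $(e_n)$ be a special approximate identity of $\KK(R)=B$.
Since $c-\sigma(q(c))\in B$, the maps $c\mapsto(e_n^{1/2}c,(1-e_n)^{1/2}c)$ form an isometry in $\DD(C,R\ul j\oplus\ul{\sigma\circ q})$. Hence
\begin{equation}\label{split}
C\prec R\ul j\oplus\ul q\ul\sigma.
\end{equation}
Let $Y_C$ and $Z_C$ be the essential parts of
\[
Y\ul j\oplus\ul\epsilon\ul\sigma:A\to C\qquad\text{and}\qquad RZ\oplus\ul qH_A:C\to A.
\]
By \eqref{A2}, \eqref{table} and \eqref{split},
\begin{gather*}
Y_CZ_C\approx YZ\oplus B_-Z\oplus A^\infty\approx A,\qquad
C\preceq RZY\ul j\oplus\ul qH_A\ul\epsilon\ul\sigma\preceq Z_CY_C,\\
Y_CR\approx Y\oplus B_-\preceq Y,\qquad Y_C\ul q=\ul\epsilon,\qquad C_+\preceq B_+\ul j\oplus\ul\epsilon\ul\sigma\preceq Y_C.
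\end{gather*}
So if we point $C$ by $Y_C$, then $j$, $\sigma$, $q$, $R$ and $C_+$ are admissible.

We claim that $[j]$ is invertible and that $x\otimes[j]=[C_+]$.
The product $x\otimes[j]$ is $(B_+,B_-,1)$, regarded as a module over $C$.
The Hilbert module $\{f\in C([0,1],C):f(1)\in B\}$, taken with both left actions and coactions and with the operator $1$, is a homotopy from $(C_+,\ul{\sigma\circ\epsilon},1)$ to this product.
It is admissible, being a subcorrespondence of a constant admissible one.
As $C_+$ and $\ul{\sigma\circ\epsilon}$ are proper, we get
\[
x\otimes[j]=[C_+]-[\sigma\circ\epsilon]=[C_+],
\]
because $A_2$ is a zero object.
Now let $r=(R,R',1)$, where $R'$ is $B$ with left action $\pi\circ q$.
The same homotopy gives $r\otimes[j]=1-[\sigma\circ q]=1$. Also $[j]\otimes r=1$, since $q\circ j=0$. This proves the claim.

Apply Corollary~\ref{complete} to $Y_C$ and $Z_C$. We obtain a properly infinite $\OO_X$, weak inverses $Y'=Y_C\ul\iota$ and $Z'=\FF Z_C$, and an isomorphism $[\iota]$.
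Let $P_A$ and $P_B$ be the essential parts of $C_+\ul\iota$ and $\ul j\ul\iota$.
They are proper, they define isomorphisms from $(A,A)$ and $(B,Y)$ to $(\OO_X,Y')$, and $[P_A]=x\otimes[P_B]$.
By Lemma~\ref{category}, it remains to show that $P_A\approx Y'$ and $P_B\approx ZY'$.
Let $E$ be $P_A$ or $YP_B$. Then $E\preceq Y'$ by admissibility.
Moreover $EZ'$ contains $C_+\ul qH_A=A^\infty$ in the first case, and $Y\ul jRZ=YZ$ in the second.
So $A\preceq EZ'$, whence $Y'\preceq EZ'Y'\preceq E$.
\end{proof}

\begin{thm}\label{main}
Let $A$ and $B$ be arbitrary systems.
\begin{enumerate}
\item The systems $A\otimes\OO_\infty\otimes\KK$ and $B\otimes\OO_\infty\otimes\KK$ are cocycle conjugate if and only if there is a tight equivalence from $A$ to $B$.
\item If $A$ and $B$ are properly infinite, the same holds for $A\otimes\KK$ and $B\otimes\KK$.
\end{enumerate}
In both cases, for every tight equivalence $(Y,Z,x,x')$ there is a cocycle conjugacy inducing the class of $x$ in $KK^\G(A,B)$.
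\end{thm}

\begin{proof}
We begin with (2). A stable cocycle conjugacy gives an equivariant Morita equivalence, and hence a tight equivalence.
Conversely, given a tight equivalence, take $P_A$ and $P_B$ from Proposition~\ref{cospan}.
By Theorem~\ref{Whitehead} their classes are those of equivariant imprimitivity bimodules $E_A:A\to\OO_X$ and $E_B:B\to\OO_X$.
The product of $E_A$ with the dual of $E_B$ is an equivariant imprimitivity bimodule from $A$ to $B$, of class $[P_A]\otimes[P_B]^{-1}=x$. Its stabilization comes from a cocycle conjugacy.

Part (1) follows from (2), Remark~\ref{Oinfty} and Lemma~\ref{category}.
\end{proof}

\begin{rem}
In particular, $A$ is properly infinite if and only if it is stably cocycle conjugate to $A\otimes\OO_\infty$.
\end{rem}

\section{Applications}\label{apps}

We now turn to classes of systems for which the homotopies in Definition~\ref{tight} are unrestricted.
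A correspondence $H:A\to\C$ is a covariant representation on a Hilbert space, a nondegenerate correspondence $D:\C\to A$ is an equivariant Hilbert module, and $DH$ is a unitary representation of $\G$.

\begin{defn}
A nonzero system $A$ is \emph{saturated} if $E\prec A$ for every $E:A\to A$.
It is \emph{$\G$-nuclear} if $A\preceq HD$ for some $H:A\to\C$ and $D:\C\to A$.
It is a \emph{Kirchberg system} if it has both properties.
The \emph{type} $\tau(A)$ is the class of unitary representations $U$ of $\G$ such that $U\preceq DH$ for some $D:\C\to A$ and $H:A\to\C$.
\end{defn}

\begin{rems}
(1) The algebra underlying a saturated system is purely infinite and simple.
Indeed, let $H$ be a faithful covariant representation, let $v$ be a weak embedding of $H\otimes A$ in $A$, and let $a,b\ge0$ with $a\ne0$.
If $\<h,ah\>=1$, then $r_n=v_n(h\otimes b^{1/2})$ satisfies $r_n^*ar_n\to b$. The case $A=\C$ is excluded by $A^\infty\prec A$.
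The algebra underlying a $\G$-nuclear system is nuclear, since the coefficients of $HD$ approximately factor through matrix algebras.

(2) The type is a Morita invariant, and it is closed under tensoring with arbitrary representations. For a group $G$ it amounts to a weak*-closed translation-invariant ideal of $B(G)$, of the kind studied in \cite{KLQ}.
\end{rems}

\begin{thm}\label{KP}
\begin{enumerate}
\item Two saturated systems $A$ and $B$ are stably cocycle conjugate if and only if they are $KK^\G$-equivalent and there are $Y:A\to B$ and $Z:B\to A$ with $A\preceq YZ$ and $B\preceq ZY$.
\item Two Kirchberg systems are stably cocycle conjugate if and only if they are $KK^\G$-equivalent and have the same type.
\end{enumerate}
When these conditions hold, every invertible element of $KK^\G(A,B)$ is induced by a cocycle conjugacy $A\otimes\KK\to B\otimes\KK$.
\end{thm}

\begin{proof}
The conditions are clearly necessary.

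For (1), let $x$ and $x'$ be Kasparov modules with mutually inverse classes. Enlarge $Y$ and $Z$ so that $x\preceq Y$ and $x'\preceq Z$, and pass to essential parts.
By saturation, $Y$ and $Z$ are weak inverses, and $A$ and $B$ are properly infinite.
By Theorem~\ref{main} and symmetry, it suffices to show that $E\prec A[0,1]$ for every $E:A\to A[0,1]$.
Let $H$ be a representation of $C[0,1]$ as in Remark~\ref{nuclear}(1), and let $c:A\to A[0,1]$ be the inclusion of the constant functions.
Then $A[0,1]\prec(A\otimes H)\ul c$ as correspondences from $A[0,1]$ to itself.
Hence $E\prec E(A\otimes H)\ul c\prec\ul c$, because $E(A\otimes H)$ is a correspondence from $A$ to $A$.

For (2), let $A\preceq HD$. Then $A=AA\preceq H(DH)D$.
Since $DH\in\tau(A)=\tau(B)$, we have $DH\preceq D'H'$ for some $D':\C\to B$ and $H':B\to\C$.
So $A\preceq Y_1Z_1$, where $Y_1=HD'$ and $Z_1=H'D$.
By symmetry $B\preceq Z_2Y_2$ for suitable $Y_2$ and $Z_2$. Apply (1) to $Y_1\oplus Y_2$ and $Z_1\oplus Z_2$.
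\end{proof}

The next result describes the range of the invariant. For amenable group actions it goes back to \cite{Kum,Mey,OS}.

\begin{thm}\label{range}
For every nonzero system $A$ there is $X:A\to A$ such that $\OO_X$, with the induced coaction, is saturated, and $\iota:A\to\OO_X$ is a $KK^\G$-equivalence.
If $A$ is $\G$-nuclear, then $\OO_X$ is a Kirchberg system of the same type as $A$.
If $A$ is saturated, then it is stably cocycle conjugate to $\OO_X$.
\end{thm}

\begin{proof}
Take $X\cong X^\infty$ as in Lemma~\ref{calculus}(4). By Proposition~\ref{Pimsner}, $\iota$ is a $KK^\G$-equivalence.
For $E:\OO_X\to\OO_X$, Proposition~\ref{Fock} gives
\[
E\prec\bigl(\FF(\ul\iota E\FF)\ul\iota\bigr)^\infty\prec\FF X\ul\iota\prec\OO_X,
\]
so $\OO_X$ is saturated.
Now use the relations $A\preceq\ul\iota\FF$ and $\OO_X\preceq\FF\ul\iota$.
Inserting them in the middle of $DH$ shows that $\tau(A)=\tau(\OO_X)$.
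If $A\preceq HD$, then $\OO_X\preceq(\FF H)(D\ul\iota)$.
If $A$ is saturated, Theorem~\ref{KP}(1) applies with $Y=\ul\iota$ and $Z=\FF$.
\end{proof}

Finally, we formulate the two hypotheses of \cite{GS} for quantum groups.
Write $A_0$ and $E_0$ for the plain versions of $A$ and $E$.
Let $A$ act on the Hilbert module $A\otimes L$ through $\delta$. This module carries two coactions,
\[
\xi\mapsto V_{23}(\xi\otimes1)\qquad\text{and}\qquad\xi\mapsto W_{32}\,\delta_{13}(\xi),
\]
where $\delta_{13}$ applies $\delta$ to the first leg.
They make it into correspondences $\II_A:A\to A_0$ and $\RR_A:A_0\to A$, respectively.
For nondegenerate $E:A\to B$ we have
\begin{equation}\label{Fell}
E\II_B\cong\II_AE_0,\qquad E_0\RR_B\cong\RR_AE.
\end{equation}
Indeed, both right-hand sides are the module $E\otimes L$, and in both cases the isomorphism is $\xi\otimes\eta\mapsto\delta(\xi)\eta$.
Its equivariance, and that of the two left actions, is the coaction identity in the two forms
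\[
(\delta\otimes\id)\delta(\xi)=V_{23}\delta(\xi)_{12}V_{23}^*=W_{23}^*\delta(\xi)_{13}W_{23}.
\]

\begin{defn}
The \emph{regular correspondence} of $A$ is $\Lambda_A=\II_A\RR_A$.
We call $A$ \emph{amenable} if $A\preceq\Lambda_A$, and \emph{shift-absorbing} if $\Lambda_A^\infty\prec A$.
\end{defn}

\begin{cor}\label{amenable}
Amenable, shift-absorbing actions of $\G$ on Kirchberg algebras are Kirchberg systems, all of the same type.
Two of them are stably cocycle conjugate if and only if they are $KK^\G$-equivalent, and every $KK^\G$-equivalence between them is induced by a stable cocycle conjugacy.
\end{cor}

\begin{proof}
Let $A$ be such a system. For nondegenerate $E:A\to A$, \eqref{Fell} and Remark~\ref{nuclear}(2) give
\[
E\preceq\Lambda_AE\cong\II_AE_0\RR_A\preceq\Lambda_A.
\]
So $E\prec\Lambda_A^\infty\prec A$, and $A$ is saturated.
Let $H_0$ be a nonzero nondegenerate plain representation of $A_0$, and let $D_0:\C\to A_0$ be the module $A_0$. The same remark gives $A\preceq\Lambda_A\preceq(\II_AH_0)(D_0\RR_A)$. So $A$ is $\G$-nuclear.

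For any $D$ and $H$ we have $DH\preceq D\Lambda_AH\cong\II_\C D_0H_0\RR_\C$.
This last representation is a multiple of $\Lambda_\C$, it belongs to $\tau(A)$, and it is nonzero for suitable $D$ and $H$.
Thus $\tau(A)=\{U:U\preceq\Lambda_\C\}$, independently of $A$. Apply Theorem~\ref{KP}(2).
\end{proof}

\begin{rems}
(1) Let $\G$ be a group $G$, and let $A$ be simple and nuclear. For $E:A\to A$, give $C_0(G,E)$ and $L^2(G,E)$ the diagonal action.
Since $C_0(G,E)\cong C_0(G)\otimes E_0$, Lemma~\ref{calculus} and Remark~\ref{nuclear}(2) give $L^2(G,E)\approx L^2(G,A)$ for all nonzero nondegenerate $E$.
By Fell absorption $L^2(G,\Lambda_A)$ is a multiple of $\Lambda_A$, so $\Lambda_A\approx L^2(G,A)$.
An action that is amenable in the usual sense has the quasicentral approximation property \cite{OS}, which gives $A\preceq L^2(G,A)$. Isometric shift-absorption gives $L^2(G,A)^\infty\prec A$ \cite[\S3]{GS}.
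So Corollary~\ref{amenable} contains the stable form of the Gabe-Szab\'o theorem.

(2) Theorem~\ref{KP}(2) goes well beyond amenable actions.
The trivial system $\C$ is $\G$-nuclear, and its type contains every representation.
For other types, let $G$ be the free group on generators $a_i,b_i$ ($i\in\mathbb N$). For $T\subset\mathbb N$ let $G_T$ be the subgroup generated by the $a_i$ and $b_i$ with $i\in T$, and put $A_T=c_0(G/G_T)\otimes\OO_2$.
The identity correspondence of $c_0(G/G_T)$ is the diagonal summand of $\ell^2(G/G_T)\otimes c_0(G/G_T)$, so $A_T$ is $G$-nuclear.
Its type consists of the representations weakly contained in one induced from $G_T$.

If $i\in T\setminus T'$, the free group $\<a_i,b_i\>$ fixes a vector in $\ell^2(G/G_T)$. It acts freely on $G/G_{T'}$, so every member of $\tau(A_{T'})$ restricts to a tempered representation of it.
Hence the types are pairwise distinct.
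By Theorem~\ref{range} we obtain continuum many Kirchberg systems that are zero in $KK^G$ and are distinguished by their types.
\end{rems}

\end{document}
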